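# The chaotic sea of coupled standard maps and Chirikov's entropy formula

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that $N$ coupled standard maps, with no noise, are nonuniformly hyperbolic and Bernoulli on a set of volume at least $1-K^{-c}$, for every $N$ and every sufficiently large kick strength $K$. Both weak and strong coupling are covered. For fixed coupling the metric entropy is $N\log(K/2)+O(K^{-c})$. For $N=1$ this is Chirikov's formula. The estimates on the exponents hold uniformly under additive noise with an arbitrary law.

## 1. Results

Let $\mathbb T=\mathbb R/2\pi\mathbb Z$, and let $W,W_0$ be real trigonometric polynomials on $\mathbb T^N$. We study the symplectic diffeomorphism of $\mathbb T^{2N}$
$$F(x,y)=(f(x)-y,\ x),\qquad f(x)=2x+K\nabla W(x)+\nabla W_0(x).$$
It preserves normalized Lebesgue measure, denoted vol. We treat two classes.

**Class I (fixed coupling).** Here $W=-\sum_i\cos x_i$, and $W_0$ has degree at most one in each variable. This includes
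$$f_i(x)=2x_i+K\sin x_i+\sum_{j\ne i}\mu_{ij}\sin(x_j-x_i)$$
for every symmetric matrix $(\mu_{ij})$. The case $N=1$, $W_0=0$ is the Chirikov standard map.

**Class II (strong coupling).** Here $W_0$ is arbitrary, and $W$ satisfies two conditions.

- Its nonzero frequencies span $\mathbb R^N$ and cannot be divided into two nonempty sets spanning complementary subspaces.
- There is no invertible affine map $A$ of $\mathbb R^N$ for which $W+W\circ A$ is constant.

The second condition holds whenever $\int W=0$ and $\int W^3\neq0$. So class II contains
$$W=-\sum_i\cos x_i+\sum_{i<j}\nu_{ij}\cos(x_i-x_j)$$
for all $N\ge2$ and all $\nu_{ij}\ge0$ with connected coupling graph. In particular it contains the strongly coupled example of [BXY].

Put $\ell=\int\log|\det D^2W|\,d\mathrm{vol}$. In class I, $\ell=-N\log2$.

**Theorem 1.** *Let $W,W_0$ belong to class I or II. There are $c,K_0>0$ such that the following hold for every $K\ge K_0$.*

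*(a) The metric entropy satisfies $|h_{\rm vol}(F)-N\log K-\ell|\le K^{-c}$.*

*(b) There is an invariant set $\Sigma$ with $\mathrm{vol}(\Sigma)\ge1-K^{-c}$ on which $F$ is Bernoulli, and in particular ergodic and mixing.*

*(c) The Lyapunov exponents on $\Sigma$ are $\pm\lambda_1,\dots,\pm\lambda_N$, where*
$$\lambda_i=\log K+O(1),\qquad \sum_i\lambda_i=N\log K+\ell+O(K^{-c}).$$
*In class I, every $\lambda_i$ equals $\log(K/2)+o(1)$ as $K\to\infty$.*

**Theorem 2.** *In the same setting, let $\omega_t$ be i.i.d. with any law on $\mathbb R^N$. Let $\lambda_1\ge\dots\ge\lambda_N$ be the top $N$ exponents of the compositions of the maps $F+(\omega_t,0)$, started at a uniform point. Their expectations satisfy the estimates of Theorem 1(c), uniformly in the law. If the law is absolutely continuous, the $\lambda_i$ are almost surely constant.*

### Previous results

Chirikov [Ch] predicted the entropy $\log(K/2)$ for the standard map. Blumenthal, Xue and Young [BXYo] obtained an exponent of order $\log K$ after adding noise that is not too small. Blumenthal, Xue and Yang [BXY] extended this to coupled maps, using noise that also randomizes tangent planes. They left additive noise open. Berger and Carrasco [BC] and Carrasco [Ca] treated standard maps driven by an Anosov system.

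Without noise, OpenAI [O] recently proved that the standard map has positive entropy for all large $K$. This gives a hyperbolic ergodic component of unspecified positive area. Slijepčević [S] improved the entropy bound to $h=\log K+O(1)$. He also showed that, for each $a<1$, the exponent is at least $a\log K$ outside a set of area $O(1/\log K)$. Both papers concern $N=1$.

To my knowledge, Theorem 1 is the first proof of positive metric entropy for genuinely coupled standard maps. Parts (a) and (b) are new also for $N=1$. They identify Chirikov's constant and show that the chaotic sea contains one Bernoulli component of nearly full area. Full area is impossible in general, because of Duarte's elliptic islands [D]. Theorem 2 treats additive noise with no lower bound on its size.

The constants $c,K_0$ depend on $N,W,W_0$ and are not computed. I do not treat nonsymmetric couplings or the limit $N\to\infty$.

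### Method

The overall plan comes from [O]. One measures the shortfall from maximal growth, shows that two fast stretches rarely cancel, and shows that a fast stretch decouples its two ends. Propositions 6 and 8 are higher-dimensional versions of these two estimates. The matching of scales, the covering argument and the use of reciprocal cosines also have their one-dimensional models in [O]. Closing the argument by a quadratic inequality appears in [S].

There are two main new ingredients. Sections 5 and 6 handle cancellation along a subspace of any dimension, and gain a power of $K$ at each step. Section 4 is a short multiscale argument that replaces those of [O, S]. Those rely on the Gromov hyperbolicity of the hyperbolic plane, which fails in higher rank. No result of [O] or [S] is assumed.

## 2. Preliminaries

Throughout, $K$ is large. Constants $c,C>0$ depend only on $N,W,W_0$ and on auxiliary constants already fixed. The distance between two subspaces is the norm of the difference of their orthogonal projections.

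An *exponential polynomial* will mean a sum of boundedly many terms $P_j(y)e^{ik_j\cdot y}$, with polynomials $P_j$ of bounded degree and bounded real frequencies $k_j$. The coefficients are unrestricted.

**Lemma 3.** *Let $\Phi\not\equiv 0$ be an exponential polynomial, and let $\|\Phi\|$ be its supremum on a real ball of radius at least $c$ in a fixed bounded region. Then $\Phi$ and each of its derivatives are $O(\|\Phi\|)$ on bounded complex sets. On bounded real sets, $\{|\Phi|\le s\|\Phi\|\}$ has measure at most $Cs^c$.*

*Proof.* On any line, $\Phi$ solves a monic constant-coefficient differential equation of bounded order $r$ with bounded coefficients. By compactness, the size of its $(r-1)$-jet at any point of a bounded set is comparable to its supremum on an interval. Applied one variable at a time, this gives the first assertion.

Now take a line through a point where $|\Phi|=\|\Phi\|$. On each short interval of this line, the real or imaginary part of some derivative of order less than $r$ has modulus at least $c\|\Phi\|$. Van der Corput's sublevel estimate and polar coordinates give the second assertion. ∎

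### Orbits and the deficit

We prove both theorems together. An *orbit* is a sequence satisfying
$$x_{t+1}+x_{t-1}=f(x_t)+\omega_t\qquad(t\in\mathbb Z).$$
Its state is $z_t=(x_t,x_{t-1})$. We take $z_0$ uniform and independent of the noise. The process is then stationary, and each $z_t$ is uniform given the noise. We lift orbits to $\mathbb R^N$ or $\mathbb C^N$ when convenient. The equation is symmetric in time, so every construction has a time-reversed version.

Put
$$H=D^2W,\qquad B=2\,\mathrm{Id}+D^2W_0,\qquad V=KH+B.$$
A *solution* is a sequence with $\xi_{t+1}+\xi_{t-1}=V(x_t)\xi_t$. Its state is $\xi(t)=(\xi_t,\xi_{t-1})$. The Wronskian $[\xi,\zeta]=\xi_t\cdot\zeta_{t-1}-\xi_{t-1}\cdot\zeta_t$ does not depend on $t$.

For an integer interval $I=[a,b)$, let $T_I$ be the symplectic matrix $\xi(a)\mapsto\xi(b)$. Fix a constant multiple $M$ of $K$ such that $\|T_I^{\pm1}\|\le M^{|I|}$. Let $\varepsilon\le10^{-3}$ be small enough for Lemma 10, and put $L=M^{1-\varepsilon}$.

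We need a nonzero trigonometric polynomial $P$ that vanishes at certain degenerate positions. In class I, take
$$P=\prod_i\cos x_i\prod_{i<j}\sin(x_i-x_j)\sin(x_i+x_j).$$
In class II, take the product of all sums of a nonempty set of nonzero Fourier terms of $W$, and of all such sums for $\det H$. Normalize it so that $|P|\le1$. (Section 6.2 shows that $\det H\not\equiv0$.) In both cases $|\det H|\ge c|P|$.

Put $\operatorname{pen}(x)=\min\{1,-\log_M|P(x)|\}$ and define the *deficit*
$$\operatorname{def}I=N|I|-\log_M\|{\wedge^N}T_I\|+\sum_{t\in I}\operatorname{pen}(x_t).$$
Then $0\le\operatorname{def}I\le(N+1)|I|$. For adjacent intervals, in either order,
$$\operatorname{def}I+\operatorname{def}I'\le\operatorname{def}(I\cup I')\le\operatorname{def}I+(2N+1)|I'|.\tag{1}$$
In particular the deficit is monotone under inclusion.

For one step, $1\le\|{\wedge^N}T_{\{0\}}\|=K^N(|\det H(x_0)|+O(1/K))$. Lemma 3, applied to $P$ and $\det H$, therefore gives, for each fixed $\tau>0$,
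$$\mathbb P(\operatorname{def}\{0\}>\tau)\le M^{-c(\tau)},\qquad \mathbb E\log\|{\wedge^N}T_{\{0\}}\|=N\log K+\ell+O(K^{-c}).\tag{2}$$

### Regular times

Suppose $I=[a,b)$ has $\operatorname{def}I<|I|$. The top $N$ singular values of $T_I$ are at least $M^{|I|-\operatorname{def}I}>1$, and the others are their reciprocals. Let $U(I)$ and $S(I)$ be the spaces of solutions that start in the top and bottom $N$ singular directions. They are Lagrangian, and they are orthogonal at times $a$ and $b$.

Say that step $t$ expands $N$-volume on $U(I)$ by the factor $M^{N-d_t'}$ and contracts it on $S(I)$ by the factor $M^{N-d_t''}$. Both $d_t'$ and $d_t''$ are nonnegative. Put $d_t=d_t'+d_t''+\operatorname{pen}(x_t)$ on $I$, and $d_t=0$ elsewhere. Then $\sum d_t\le2\operatorname{def}I$. No direction expands or contracts by more than $M$ in one step, so
$$|\xi(t+1)|\ge M^{1-d_t}|\xi(t)|\ \text{ on }U(I),\qquad |\xi(t+1)|\le M^{d_t-1}|\xi(t)|\ \text{ on }S(I).\tag{3}$$

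Call $t\in(a,b)$ *regular* if $\sum_{|j-t|\le l}d_j\le\varepsilon l$ for all $l\ge1$. By the Hardy–Littlewood maximal inequality, at most $C\varepsilon^{-1}\operatorname{def}I$ times in $(a,b)$ are irregular. At a regular time, $|P(x_t)|\ge M^{-\varepsilon}$, so $\|V(x_t)^{-1}\|\le C/L$. Moreover
$$|\xi(j)|\le L^{-|j-t|}|\xi(t)|\quad\text{if }\xi\in U(I),\ a\le j\le t,\quad\text{or if }\xi\in S(I),\ t\le j\le b.\tag{4}$$
In particular $|\xi_{t-1}|\le|\xi(t)|/L$ on $U(I)$, and $|\xi_t|\le|\xi(t)|/L$ on $S(I)$.

### Angles

Let $I^-=[a,t)$ and $I^+=[t,b)$ have deficits smaller than their lengths. Let $\theta(I^-,I^+)$ be the sine of the smallest angle between $U(I^-)$ and $S(I^+)$ at time $t$. It is 1-Lipschitz in each of these subspaces.

**Lemma 4.**

*(i) $\operatorname{def}(I^-\cup I^+)\le\operatorname{def}I^-+\operatorname{def}I^++N\log_M(1/\theta(I^-,I^+))$.*

*(ii) Suppose $I\subset I'$ have the same left endpoint and $\operatorname{def}I'\le|I|/4$. At that endpoint, $S(I)$ and $S(I')$ are within distance $M^{-3|I|/2}$. The same holds for $U$ at a common right endpoint.*

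*(iii) If $\operatorname{def}\{t-1\}$ and $\operatorname{def}\{t\}$ are at most $1/4$, then $\theta(\{t-1\},\{t\})\ge1-2M^{-3/4}$.*

*Proof.* (i) The orthogonal projection of $U(I^-)$ onto $U(I^+)$ has determinant at least $\theta^N$ in modulus. So $T_{I^+}$ expands volume on $U(I^-)$ by at least $\theta^N\|{\wedge^N}T_{I^+}\|$.

(ii) A unit vector $w\in S(I')$ satisfies $|T_Iw|\le M^{|I'|-|I|}|T_{I'}w|\le M^{-3|I|/4}$. On the other hand, $|T_Iw|\ge M^{3|I|/4}\operatorname{dist}(w,S(I))$.

(iii) The two spaces lie within $M^{-3/4}$ of $\{\xi_{t-1}=0\}$ and $\{\xi_t=0\}$ respectively. ∎

### Nonlinear control

**Lemma 5.** *Let $\xi$ be a complex solution along a real orbit, with $|\xi(j)|\le\rho L^{j-t}$ for $0\le j\le t$, where $\rho=O(M^{1-3\varepsilon})$. The orbit with the same noise and $\tilde z_0=z_0+\xi(0)$ satisfies*
$$|\tilde z_j-z_j-\xi(j)|\le C\rho^2M^{-1+2\varepsilon}L^{2(j-t)}\qquad(0\le j\le t).$$

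*Proof.* Call the left side $e_j$, and argue by induction. If the bound holds at $j<t$, then $|\tilde z_j-z_j|\le2\rho L^{j-t}\le1$. Hence $e_{j+1}\le Me_j+CM\rho^2L^{2(j-t)}$. Sum the resulting geometric series, whose ratio is $M/L^2=M^{-1+2\varepsilon}$. ∎

**Stable discs.** Suppose $t<b$, and an $N$-dimensional space of solutions satisfies
$$|\xi(j)|\le4L^{t-j}|\xi(t)|\qquad(t\le j\le b).\tag{5}$$
Then $y=\xi_{t-1}$ is a coordinate on this space. Let $g(y)$ be the state at time $t$ of the orbit through $z_b+\xi(b)$. Lemma 5 in reversed time gives, for complex $|y|\le40N$,
$$g(y)=z_t+(0,y)+O(M^{-1/2}).\tag{6}$$
It also shows that this orbit stays within $CL^{t-j}$ of $z_j$ for $t\le j\le b$. By Cauchy's estimate, (6) holds in $C^1$ on $|y|\le20N$.

So the real image of $g$ contains an analytic graph through $z_t$, of slope $O(M^{-1/2})$, over the ball of radius $10N$ about $x_{t-1}$. We call this graph a *stable disc*. Time reversal gives *unstable discs*, which are graphs over the other coordinate. By the contraction principle, a stable disc and an unstable disc with centres in $[0,2\pi]^{2N}$ meet exactly once, and they meet transversally.

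## 3. Gluing and decoupling

Let $R_n(t)$ be the *resonance* event
$$\operatorname{def}[t-n,t)\le\delta n,\qquad\operatorname{def}[t,t+n)\le\delta n,\qquad\theta([t-n,t),[t,t+n))\le M^{-n}.$$

**Proposition 6.** *There are $\delta\in(0,1/4)$ and $c>0$ such that $\mathbb P(R_n(t))\le M^{-cn}$ for all $n\ge1$.*

The proof occupies Sections 5 and 6.

**Lemma 7 (gluing).** *There is a constant $C_0\ge3$ with the following property. Let $I^\pm$ be adjacent at $t$, with deficits at most $s$, where $s\ge M^{-1/2}$. Unless $R_{\lceil s/\delta\rceil}(t)$ occurs, $\operatorname{def}(I^-\cup I^+)\le C_0s$.*

*Proof.* If $s\le\delta$, Lemma 4(ii) and (iii) give $\theta(I^-,I^+)\ge1-4M^{-3/4}$, and we apply Lemma 4(i).

Otherwise $r=\lceil s/\delta\rceil\le2s/\delta$. If one interval is shorter than $r$, use (1). If not, Lemma 4(ii) gives $\theta(I^-,I^+)\ge M^{-r}-2M^{-3r/2}\ge M^{-2r}$, and Lemma 4(i) applies again. ∎

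By iteration, if $q$ given consecutive intervals have deficits at most $s$, their union has deficit at most $C_0^{q-1}s$, outside an event of probability at most $qM^{-cs}$.

Fix $\delta_1\in(0,1)$ so small that an interval of length $n$ and deficit at most $\delta_1n$ has at most $n/200$ irregular times.

**Proposition 8.** *Fix the noise. Let $I=[a,b)$ have length $n\ge1000$, and let $Q,Q'\subset\mathbb T^{2N}$ be cubes with sides in $[M^{-n/4},1]$. Then*
$$\mathrm{vol}\{z_a\in Q,\ z_b\in Q',\ \operatorname{def}I\le\delta_1n\}\le C\,\mathrm{vol}(Q)\,\mathrm{vol}(Q').$$

*Proof.* Consider triples $a'<t<b'$ taken from the first, the central and the last twentieth of $(a,b)$. On the event, at least half of these triples consist of regular times. It therefore suffices to fix a triple and bound the measure of the set $\mathcal E$ of states $z_t\in[0,2\pi)^{2N}$ in the event for which this triple is regular.

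Take $z\in\mathcal E$ and a solution with $\xi_{b'}=0$. Decompose it as $\xi^U+\xi^S$. By (4), for $t\le j\le b'$,
$$|\xi^U(j)|\le|\xi^U(b')|\le2L^{-1}|\xi^S(b')|\le2L^{t-b'-1}|\xi^S(t)|.$$
So these solutions satisfy (5) on $[t,b']$. They give a stable disc through $z$ on which the lifted coordinate $x_{b'}$ is constant. Along this disc $z_b$ moves by at most $CM^{b-b'}L^{t-b'}\le M^{-n/4}$, so it stays in the tripled cube $3Q'$.

Put $J^+=|\det\partial x_{b'}/\partial x_t|$, with $x_{t-1}$ held fixed. By symplecticity, $J^+=|\det\partial x_{t-1}/\partial x_{b'-1}|$, with $x_{b'}$ held fixed. In the construction of the disc, $x_{b'-1}$ is an invertible affine function of $y$. So the $C^1$ form of (6) shows that $J^+$ is nonzero and varies by a factor at most 2 along the disc.

In the same way we get an unstable disc on which $x_{a'-1}$ is constant, $z_a\in3Q$, and $J^-=|\det\partial x_{a'-1}/\partial x_{t-1}|$ varies by a factor at most 2. Since both discs have small slope, the map $z\mapsto(x_{b'},x_{a'-1})$ has Jacobian at least $J^+J^-/2$ on $\mathcal E$.

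Fix $(x^\circ,y^\circ)\in[0,2\pi)^{2N}$. Let $z^+$ be the point of the stable disc with second coordinate $y^\circ$. Let $z^-$ be the point of the unstable disc with first coordinate $x^\circ$. Near $z^+$ the stable disc is a regular level set of $x_{b'}$, so by analyticity $z^+$ determines the disc over $[0,2\pi]^N$. The same is true of $z^-$. Hence $z\mapsto(z^+,z^-)$ is injective.

The area formula writes $\operatorname{Leb}\mathcal E$ as the integral, over the values of $(x_{b'},x_{a'-1})$, of the sum of the reciprocal Jacobians at their preimages. Each term is at most $C/(J^+(z^+)J^-(z^-))$. By injectivity the sum is bounded by a product of two sums, one over $z^+$ and one over $z^-$. Applying the area formula to each factor gives
$$\operatorname{Leb}\mathcal E\le C\operatorname{Leb}\{x:\ z_b(x,y^\circ)\in3Q'\}\cdot\operatorname{Leb}\{y:\ z_a(x^\circ,y)\in3Q\},$$
where $x,y$ range over $[-1,2\pi+1]^N$. Average over $(x^\circ,y^\circ)$ and use the invariance of volume. ∎

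At a given scale $n$, write $Y_i=\operatorname{def}[in,(i+1)n)/n$. Fix a power of two $\Lambda\ge1000N$. For fixed Lipschitz functions $g_1,g_2:\mathbb R^2\to[0,1]$ and $j-i\ge\Lambda$, we obtain
$$\mathbb E\big[g_1(Y_{i-1},Y_i)\,g_2(Y_{j-1},Y_j);\ \operatorname{def}[in,jn)\le\delta_1n\big]\le C\prod_{r=1,2}\big(\mathbb Eg_r(Y_0,Y_1)+M^{-n}\big).\tag{7}$$
Indeed, for fixed noise, $Y_{i-1}$ and $Y_i$ are $M^{(N+3)n}$-Lipschitz functions of $z_{in}$, by the chain rule and $\|{\wedge^N}T_I\|\ge1$. Partition the torus into cubes of side comparable to $M^{-(j-i)n/4}$ and apply Proposition 8. The two resulting volume integrals depend on disjoint sets of noise variables, so their expectation factorizes.

## 4. The deficit stays small at all scales

Put
$$\Delta_k=2^{-k}\,\mathbb E\operatorname{def}[0,2^k)-\mathbb E\operatorname{def}\{0\}.$$
By (1), this sequence is nondecreasing, and $\Delta_0=0$.

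**Proposition 9.** *For all $k$, we have $\Delta_k\le K^{-c}$ and $\mathbb P(\operatorname{def}[0,2^k)>2^k\delta_1/2)\le K^{-c}$.*

The idea is that a fast block is rarely flanked by slow behaviour on both sides. As a result, a typical time has a fast side at every scale.

*Proof.* Fix a power of two $J\ge80NC_0$, and put
$$\tau_0=\frac{\delta_1}{6C_0^\Lambda},\qquad\tau_1=\frac{\tau_0}{\Lambda C_0^2},\qquad\tau_2=\frac{\tau_1}{C_0^{\Lambda J}},\qquad\varphi(x)=(x-\tau_2/8)_+.$$
Let $\eta=M^{-c_1}$, where $c_1\le1/2$ is small enough for two purposes. First, $\mathbb P(\operatorname{def}\{0\}>\tau_2/8)\le\eta$. Second, gluing boundedly many intervals with a deficit bound $s\ge\tau_2n$ fails with probability at most $C\eta^n$.

Fix $k$, put $\bar\Delta=\Delta_k+\eta$, and assume that $\bar\Delta$ is below a small constant. We will prove
$$\Delta_{k+1}\le C(\eta+\bar\Delta^2),\tag{8}$$
with $C$ independent of $k$. Induction then gives $\Delta_k\le2C\eta$ for all $k$. The second assertion follows from (9) below.

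**Step 1: two moment bounds.** At scale $n=2^j$, put $v_j=\mathbb E|\varphi(Y_0)-\varphi(Y_1)|^2$. The variable $\operatorname{def}[0,2n)/2n$ equals $(Y_0+Y_1)/2$ plus a nonnegative term of mean $\Delta_{j+1}-\Delta_j$. The function $\varphi$ is convex and nonnegative, and $\varphi,\varphi^2$ are Lipschitz on $[0,N+1]$.

So doubling the scale increases $\mathbb E\varphi(Y_0)$ by at most $\Delta_{j+1}-\Delta_j$. It increases $\mathbb E\varphi(Y_0)^2$ by at most $C(\Delta_{j+1}-\Delta_j)-v_j/4$. Both expectations are $O(\eta)$ at scale 1. Therefore
$$\mathbb P(Y_0\ge\tau_2/4)\le C\bar\Delta\quad(j\le k),\qquad\sum_{j<k}v_j\le C\bar\Delta.\tag{9}$$

**Step 2: transitions are summable over scales.** At scale $n=2^j$, put
$$u_j=\mathbb P(Y_0\le2\tau_0,\ Y_1\ge\tau_2/2).$$
Let $\chi:\mathbb R\to[0,1]$ be Lipschitz, equal to 1 on $[\tau_2/2,4\tau_0]$, and zero outside $(\tau_2/4,5\tau_0)$. It is a Lipschitz function of $\varphi$, so by stationarity
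$$\mathbb E\chi(Y_0)^2\le\mathbb E[\chi(Y_0)\chi(Y_{\Lambda+1})]+Cv_j.$$
Outside an event of probability $Cv_j$, the inequality $\chi(Y_0)>0$ implies $Y_1,\dots,Y_\Lambda\le6\tau_0$. Outside a further event of probability $C\eta^n$, gluing then gives $\operatorname{def}[n,(\Lambda+1)n)\le\delta_1n$. By (7),
$$\mathbb E\chi(Y_0)^2\le C(\mathbb E\chi(Y_0))^2+C(v_j+\eta^n).$$
By Cauchy–Schwarz and (9), the first term on the right is at most $C\bar\Delta\,\mathbb E\chi(Y_0)^2$. It can be absorbed on the left.

On the event defining $u_j$, either $\chi(Y_1)=1$ or $\varphi(Y_1)-\varphi(Y_0)\ge2\tau_0$. Hence $u_j\le C(v_j+\eta^n)$, and
$$\sum_{j<k}u_j\le C\bar\Delta.\tag{10}$$

**Step 3: isolated blocks are rare.** The *flanks* of a block of length $n$ are the two adjacent intervals of length $Jn$. Call the block *isolated* if its deficit is at most $\tau_1n$, while both flanks have deficit greater than $\tau_1n$. We claim that
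$$\sum_{n\le2^k\text{ dyadic}}\mathbb P([0,n)\text{ is isolated})\le C(\eta+\bar\Delta^2).\tag{11}$$
For $n<\Lambda$, gluing the single steps of one flank shows that the probability is $O(\eta)$.

For $n\ge\Lambda$, work at scale $n'=n/\Lambda=2^j$, and discard gluing failures of total probability $C\eta^{n'}$. Any run of blocks with $Y\le\tau_2$ inside a flank then has deficit at most $\tau_1n$. So if $[0,n)$ is isolated, each flank contains a block with $Y>\tau_2$. Let $Y_{i-1}$ and $Y_{i'}$ correspond to the nearest such blocks on the left and on the right.

The interval $[in',i'n')$ between them consists of at most three pieces of deficit at most $\tau_1n$. Its deficit is thus at most $C_0^2\tau_1n=\tau_0n'$. In particular $Y_{i'-1}\le\tau_0$.

Apply (7) to Lipschitz majorants of the events $\{Y_{i-1}>\tau_2\}$ and $\{Y_{i'-1}\le\tau_0,\ Y_{i'}>\tau_2\}$. These can be chosen with means at most $C\bar\Delta$ and $u_j$. There are boundedly many pairs $(i,i')$, so the probability of isolation is at most $C\bar\Delta u_j+C\eta^{n'}$. Now (10) gives (11).

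**Step 4: a typical time has a fast side at every scale.** Call $t$ *clean* if:

- $\operatorname{def}[t,t+J)\le\tau_1$;
- no event $R_r(t)$, $r\ge1$, occurs;
- for no dyadic $n\le2^k$ is $[t+n,t+2n)$ or $[t-2n,t-n)$ isolated.

By gluing, Proposition 6 and (11), a given time is unclean with probability at most $C(\eta+\bar\Delta^2)$.

Let $t$ be clean. For every dyadic $n\le2^k$, one of the two blocks just named has deficit at most $\tau_1n$. This holds for $n=1$. If it holds for $n$, then that block is not isolated, so one of its flanks has deficit at most $\tau_1n$. This flank contains $[t+2n,t+4n)$ or $[t-4n,t-2n)$, which continues the induction. Extending the same flank by at most $2n$ steps and using (1), we also get
$$\min\{\operatorname{def}[t-Jn,t),\ \operatorname{def}[t,t+Jn)\}\le7Nn.\tag{12}$$

**Step 5: slow intervals contain many unclean times.** Let $I$ have dyadic length at most $2^{k+1}$, and suppose that fewer than $|I|/J$ of its times are unclean. We show that $\operatorname{def}I\le|I|/8$.

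If $|I|<J$, the first time of $I$ is clean, which suffices. Otherwise $|I|=Jn$, and the times of $I$ in some residue class modulo $n$ are all clean. Each of them cuts $I$ into a left and a right part, and by (12) one of these parts has deficit at most $7Nn$.

Choose the last cut whose left part has deficit at most $7Nn$; the first cut has this property. The right part at the chosen cut has deficit at most $10Nn$. This follows from (1) and the bound at the next cut, or trivially if there is no next cut. Lemma 7 gives $\operatorname{def}I\le10NC_0n\le|I|/8$.

**Step 6: conclusion.** By Step 5 and the maximal ergodic theorem, outside an event of probability $C(\eta+\bar\Delta^2)$ we have
$$\operatorname{def}\{0\}\le1/8,\qquad\operatorname{def}[-2^j,0)\le2^j/8\quad(0\le j\le k+1).$$
Then, for $1\le s<2^{k+1}$, Lemma 4(ii) along dyadic scales puts $U([-s,0))$ within $CM^{-3/2}$ of $U(\{-1\})$. Lemma 4(iii) and (i) give
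$$\operatorname{def}[-s,1)-\operatorname{def}[-s,0)-\operatorname{def}\{0\}\le\eta.$$
On the exceptional event the left side is at most $2N+1$. By stationarity, its expectations sum over $s$ to $2^{k+1}\Delta_{k+1}$. This proves (8). ∎

## 5. Resonances are rare

We prove Proposition 6 for $t=0$ and each fixed realization of the noise. A resonance forces an approximate identity between the past and the future at many pairs of times. The next lemma, proved in Section 6, shows that each such identity is a real constraint.

For $X=(X^+,X^-)\in\mathbb R^N\times\mathbb R^N$, let $H,B,V$ denote the corresponding block diagonal matrices. Put $G=H^{-1}$ and $\mathcal D=\det H$. Call a subspace *split* if it is the direct sum of a subspace of each half.

Given a subspace $\mathcal K\subset\mathbb R^{2N}$ and $v\in\mathcal K^\perp$, a *test function for $v$* is a function on $\mathcal K$ of the form
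$$\mathcal R(y)=(v+p(y))\cdot Gv+v\cdot(\partial_{q(y)}G)v-K^{-1}Gv\cdot BGv-Q(y).\tag{13}$$
Here $G$, its directional derivative and $B$ are evaluated at $X+y$. The maps $p,q:\mathcal K\to\mathbb R^{2N}$ are polynomials of degree at most 2 with coefficients at most $M^{-0.99}$. The polynomial $Q$ has degree at most 10 and arbitrary coefficients. Note that $\mathcal D(X+y)^2\mathcal R(y)$ is an exponential polynomial.

**Lemma 10.** *Let $\varepsilon$ be sufficiently small and $K$ large. Suppose that $|P(X^\pm)|\ge M^{-\varepsilon}$, that $\dim\mathcal K\ge N$, and that $\mathcal K$ has distance at least $M^{-0.55}$ from every split subspace. Then there is $v\in\mathcal K^\perp$, with $|v|\le2N$, such that every test function for $v$ satisfies*
$$\sup_{y\in\mathcal K,\ |y|\le1}|\mathcal D(X+y)^2\mathcal R(y)|\ge M^{-1.6}.$$

We choose $\gamma$ small in terms of $\varepsilon$, and then $\delta$ small in terms of $\gamma$. If $\delta n\le1/4$, Lemma 4(ii) and (iii) show that $R_n(0)$ is empty. So assume $n>1/(4\delta)$.### 5.1. The type of a resonant point

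Let $z=z_0\in R_n(0)$. Write $x_t^+=x_t$ and $x_t^-=x_{-1-t}$, and similarly for solutions. Each of these two orbits has spaces $U^\pm,S^\pm$, weights and regular times on $[0,n)$. Identify a solution with its initial state $w=\xi(0)\in\mathbb R^{2N}$. The smallest principal sine between $S^+$ and $S^-$ is at most $M^{-n}$.

Put $m_0=\lfloor n/4\rfloor$ and $m_{j+1}=\lfloor\gamma m_j/4\rfloor$. The $N$ intervals $(M^{-4m_j},M^{-\gamma m_j})$, $0\le j<N$, are disjoint and miss the smallest sine. So one of them contains none of the $N$ principal sines. Call its scale $m$. For small $\delta$ we have $\gamma m\ge\max\{\delta n,1\}$. Thus the total weight on each side is at most $2\gamma m$.

Let $\Psi\subset S^+$ be spanned by the principal directions with sine at most $M^{-4m}$. Then $1\le\dim\Psi\le N$. By choosing a maximal minor, we find a coordinate subspace $\Pi$, complementary to $\Psi$, on which $|w|\le C\operatorname{dist}(w,\Psi)$. The gap in the sines gives
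$$\operatorname{dist}(w,S^-)\le M^{-4m}|w|\ \text{ on }\Psi,\qquad|w|\le CM^{\gamma m}\max_\pm\operatorname{dist}(w,S^\pm)\ \text{ on }\Pi.\tag{14}$$

For $0\le t,t'\le m$, put
$$\kappa(t,t')=\log_M\max_{0\ne\psi\in\Psi}\frac{|\psi^+(t)|}{|\psi^-(t')|}.$$
A *matched pair* consists of times $t^\pm\in[(1-\varepsilon/2)m,m]$, each regular on its side, with $|\kappa(t^+,t^-)|\le1/2$. We claim that there are $r=\lceil\varepsilon m/8\rceil$ matched pairs, strictly increasing in both entries.

By (3) and (14), $|\kappa(t,t')-(t'-t)|\le3\gamma m$. Also, $\kappa$ changes by at most 1 when $t'$ does. Take a regular even time $t$ in the window $[(1-\varepsilon/2)m,m]$, at distance at least $5\gamma m$ from its ends. Let $t'$ be the first time with $\kappa(t,t')\ge-1/2$. Then $|\kappa(t,t')|\le1/2$, and $t'$ lies in the window.

By (4), passing to a later even $t$ lowers $\kappa(t,\cdot)$ by more than 1. So $t\mapsto t'$ is strictly increasing. Irregular times on either side cost at most $C\gamma m/\varepsilon$ pairs, which proves the claim.

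The *type* of $z$ consists of $m$, $\Pi$ and the list of $r$ pairs, each chosen first in some fixed order. For each of the $N$ possible scales $m$ there are at most $C4^m$ types.

### 5.2. Coordinates at a matched pair

Fix $z$ and one of its pairs, and put $X=(x^+_{t^+},x^-_{t^-})$. Work on one side and drop the sign. Let $\Xi_j$ be the matrix solution whose columns span $U$, with $\Xi_t=\mathrm{Id}$. Let $Z_j$ be the matrix solution with $Z_t=0$ and $Z_{t-1}=\mathrm{Id}$. For $1\le l\le t$,
$$\|\Xi_{t-l}\|\le2L^{-l},\qquad\|Z_{t-l}\|\le M^{l-1}.\tag{15}$$
Every solution has the form $\Xi\alpha+Z\beta$, where $\alpha=\xi_t$ and $\beta=\xi_{t-1}-\Xi_{t-1}\xi_t$. Since $U$ is Lagrangian, the Wronskian becomes $\alpha\cdot\beta'-\beta\cdot\alpha'$.

Combine the two sides into vectors $\alpha(w),\beta(w)\in\mathbb R^{2N}$. The Wronskians on the two sides are opposite, so
$$\alpha(w)\cdot\beta(w')=\beta(w)\cdot\alpha(w').\tag{16}$$

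**Solutions in $\Pi$.** By (3) and (14), $|\alpha(w)|\ge M^{(1-\varepsilon/2-4\gamma)m}|w|$ for $w\in\Pi$. So on each side the $S$-component at time $j$ is at most
$$M^{2\gamma m-j}|w|\le M^{-j}L^{-m}|\alpha(w)|.$$
The $U$-component obeys (4) and does not contribute to $\beta$. Hence, for $w\in\Pi$,
$$|\xi^\pm(j)|\le CL^{j-t^\pm}|\alpha(w)|\quad(0\le j\le t^\pm),\qquad|\beta(w)|\le M^{-1.9m}|\alpha(w)|.\tag{17}$$
Put $\mathcal K=\alpha(\Pi)$, so that $y=\alpha(w)$ is a linear coordinate on $\Pi$. On $\Pi$ we can write $\beta=\Gamma\alpha$, with a matrix $\Gamma$ of norm at most $M^{-1.9m}$.

**Solutions in $\Psi$.** Let $\psi\in\Psi$. Up to time $m+2$, its $U^-$-component is at most $M^{2-3m}|\psi(0)|$, whereas $|\psi^-(t^-)|\ge M^{-m}|\psi(0)|$. So on both sides (4) gives
$$\psi_t=O(L^{-1}|\psi_{t-1}|),\qquad\psi_{t+1}=O(L^{-2}|\psi_{t-1}|).$$
The linear equation at time $t$ now yields
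$$\alpha=V(X)^{-1}\beta+O(L^{-3}|\beta|)\qquad\text{on }\Psi.\tag{18}$$
This remains true if $\Xi_{t-1}$, in the definition of $\beta$, is replaced by any matrix of norm $O(1/L)$.

By (16)–(18) and a dimension count, $\beta(\Psi)$ is within $CM^{-1.9m}$ of $\mathcal K^\perp$. Because the pair is matched, the maximum of $|v^+|/|v^-|$ over $v\in\beta(\Psi)$ lies in $[cM^{-1/2},CM^{1/2}]$.

For a subspace within a small distance $s$ of a split subspace, this maximum is either at least $c/s$ or at most $Cs$. Orthogonal complements of split subspaces are split. So $\mathcal K$ has distance at least $cM^{-1/2}$ from every split subspace, and Lemma 10 applies to $X$ and $\mathcal K$.

### 5.3. Moving the point

For $y\in\mathcal K\otimes\mathbb C$, let $z(y)=z+w$, where $w\in\Pi\otimes\mathbb C$ and $\alpha(w)=y$. Let $X(y)$ be the pair of positions of its orbit at the times $t^\pm$. Lemma 5 and (17) give
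$$X(y)=X+y+O(M^{-1+2\varepsilon}|y|^2)\qquad(|y|\le M^{1-3\varepsilon}).\tag{19}$$

Work again on one side. Let $j=t-l$ and $|y|\le M^{(1-3\varepsilon)l}$. Lemma 5 with final time $j$ shows that $V(x_j)$ changes by a matrix $\dot V=O(M|y|L^{-l})$.

Express the state of a solution along $z(y)$ in the unperturbed frame $\Xi(j),Z(j)$. Taking Wronskians with $Z$ and $\Xi$ shows that step $j$ multiplies these coordinates by $\mathrm{Id}+\mathcal N$, where
$$\mathcal N=\begin{pmatrix}Z_j^\top\dot V\Xi_j&Z_j^\top\dot VZ_j\\-\Xi_j^\top\dot V\Xi_j&-\Xi_j^\top\dot VZ_j\end{pmatrix}=\begin{pmatrix}O(\sigma_l)&O(\sigma_l\varrho_l)\\O(\sigma_l/\varrho_l)&O(\sigma_l)\end{pmatrix}.$$
Here $\sigma_l=|y|M^{-(1-2\varepsilon)l}$ and $\varrho_l=M^{l-1}L^l$, and the bounds come from (15).

The product of the steps $0,\dots,t-l$ factors as
$$\begin{pmatrix}A_l&0\\\Omega_l&\tilde A_l\end{pmatrix}\begin{pmatrix}\mathrm{Id}&E_l\\0&\mathrm{Id}\end{pmatrix}.$$
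Starting from the identity at $l=t+1$, the factors are given by
$$\begin{aligned}A_l&=(\mathrm{Id}+\mathcal N_{11})A_{l+1}+\mathcal N_{12}\Omega_{l+1},&\Omega_l&=\mathcal N_{21}A_{l+1}+(\mathrm{Id}+\mathcal N_{22})\Omega_{l+1},\\E_l-E_{l+1}&=A_l^{-1}\mathcal N_{12}\tilde A_{l+1},&\tilde A_l&=(\mathrm{Id}+\mathcal N_{22})\tilde A_{l+1}-\Omega_l(E_l-E_{l+1}).\end{aligned}$$
By downward induction, these matrices are holomorphic on $|y|\le M^{(1-3\varepsilon)l}$, and there
$$A_l-\mathrm{Id},\quad\tilde A_l-\mathrm{Id},\quad\varrho_l\Omega_l,\quad(E_l-E_{l+1})/\varrho_l\quad\text{are all }O(\sigma_l).\tag{20}$$
The constants do not grow, because $\sigma_l\le M^{-\varepsilon}$, $\sigma_{l+1}=M^{-1+2\varepsilon}\sigma_l$ and $\varrho_{l+1}\ge\varrho_l$.

Let $A,\tilde A,\Omega,E$ be the matrices for $l=1$, with the two sides combined block diagonally. From now on $|y|\le10$. Summing (20) gives $\|E\|\le M^{1.1m}$.

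The increment $E_l-E_{l+1}$ is at most $M^{2l}$ on a ball of radius $M^{(1-3\varepsilon)l}$. By Cauchy's estimate, it differs from its Taylor polynomial of degree 5 by $O(M^{-3l})$. Hence
$$E(y)=\text{a polynomial of degree at most 5}+O(M^{-3}).\tag{21}$$

### 5.4. The identity forced by a resonance

Suppose $y$ is real and $z(y)$ is a resonant point of the same type as $z$. Let $\Psi'$ be its space from Section 5.1. It has the same dimension as $\Psi$, since both are complementary to $\Pi$.

For $w\in\Psi'$, let $\alpha=\alpha(w)$ and $\beta=\beta(w)$ be computed at the base point $z$. The solution along $z(y)$ with initial state $w$ has final coordinates
$$A(\alpha+E\beta)\qquad\text{and}\qquad\Omega(\alpha+E\beta)+\tilde A\beta.$$
These satisfy (18) with $X(y)$ in place of $X$. Since $\Omega=O(M^{-2+3\varepsilon})$, we get
$$\alpha+E\beta=A^{-1}V(X(y))^{-1}\tilde A\beta+O(L^{-3}|\beta|).\tag{22}$$

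Write $w=\psi+\xi$ with $\psi\in\Psi$ and $\xi\in\Pi$. Put $v=\beta(\psi)$ and $a=\alpha(\xi)$. Then $\alpha=\alpha(\psi)+a$ and $\beta=v+\Gamma a$, with $|\alpha(\psi)|\le|v|$. Since $\|E\|\|\Gamma\|\le M^{-0.8m}$, equation (22) gives successively
$$|a|\le CM^{1.1m}|v|,\qquad a=-Ev+O(M^{0.3m}|v|).$$
In particular $w\mapsto v$ is injective, so it maps $\Psi'$ onto $\beta(\Psi)$. We may therefore prescribe any bounded $v\in\beta(\Psi)$, independently of $y$.

Take the scalar product of (22) with $v$. By (16), $v\cdot a=\alpha(\psi)\cdot\Gamma a=O(M^{-0.8m})$. So the left side is
$$v\cdot\alpha(\psi)+v\cdot Ev-v\cdot E\Gamma Ev+O(M^{-0.5m}).$$
By (21), this differs by $O(M^{-3})$ from a polynomial in $y$ of degree at most 10, which depends only on $z$, the pair and $v$. Multiplying by $K$, we obtain
$$K\,v\cdot A^{-1}V(X(y))^{-1}\tilde Av=Q(y)+O(M^{-2+3\varepsilon}).\tag{23}$$
The same statement holds for bounded $v\in\mathcal K^\perp$, since this space is within $CM^{-1.9m}$ of $\beta(\Psi)$.

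Now apply Cauchy's estimate to (19) and (20). Up to errors $O(M^{-2+5\varepsilon})$, the matrices $A^{-1}-\mathrm{Id}$ and $\tilde A-\mathrm{Id}$ are linear in $y$, and $X(y)-X-y$ is quadratic in $y$. Their coefficients are $O(M^{-1+2\varepsilon})$.

The times $t^\pm$ are regular for $z(y)$. So $\|G\|\le CM^\varepsilon$ on the segment from $X+y$ to $X(y)$, and there
$$KV^{-1}=G-K^{-1}GBG+O(M^{-2+3\varepsilon}).$$
Expanding (23) to first order gives the following conclusion.

*For each bounded $v\in\mathcal K^\perp$ there is a test function $\mathcal R$ such that $|\mathcal R(y)|\le M^{-1.9}$ whenever $|y|\le10$ and $z(y)$ is resonant of the same type as $z$.*

Choose $v$ by Lemma 10. Put $\Phi=\mathcal D^2\mathcal R$, and let $\|\Phi\|\ge M^{-1.6}$ be its supremum on the unit ball. By the derivative bound in Lemma 3, $|\Phi|\le CM^{-0.3}\|\Phi\|$ within distance $M^{-1/2}$ of any such $y$. The sublevel bound in Lemma 3 gives
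$$\operatorname{Leb}_{\mathcal K}\big(M^{-1/2}\text{-neighbourhood of }\{|y|\le10:\ z(y)\text{ has the type of }z\}\big)\le CM^{-c}.\tag{24}$$

### 5.5. Covering

Fix a type and a translate of $\Pi$. Let $\mathcal E$ be the set of resonant points of this type in the translate and in $[0,2\pi)^{2N}$. For $z\in\mathcal E$, the $i$-th pair defines a norm $\|w\|_{z,i}=|\alpha(w)|$ on $\Pi$. Let $\mathcal B_i(z)$ be its open unit ball centred at $z$, and put $\mathcal O_i=\bigcup_{z\in\mathcal E}\mathcal B_i(z)$. These norms have two properties.

- If $\mathcal B_i(z)$ meets $\mathcal B_i(z')$, the two norms agree up to a factor $1+o(1)$. Indeed, by (19) and Cauchy's estimate, both are that close to the norm defined by the derivative of $(x^+_{t^+},x^-_{t^-})$ at a common point.
- By (17), $\|w\|_{z,i}\le CL^{-1}\|w\|_{z,i+1}$.

Choose a maximal disjoint family of balls $\mathcal B_i(z)$. Every $z'\in\mathcal E$ satisfies $\|z'-z\|_{z,i}\le3$ for some chosen $z$. In that norm, $\mathcal B_{i+1}(z')$ lies within $M^{-1/2}$ of $z'$. Summing (24) over the chosen balls gives
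$$\operatorname{Leb}\mathcal O_{i+1}\le CM^{-c}\operatorname{Leb}\mathcal O_i.$$
The set $\mathcal O_1$ is uniformly bounded, so $\operatorname{Leb}\mathcal E\le C(CM^{-c})^{r-1}$.

Integrate over the translates of $\Pi$ and sum over the types. Since $r-1\ge\varepsilon m/16$ and $m\ge\delta n$, the factor $C4^m$ is absorbed for large $M$. This proves Proposition 6. ∎

## 6. Proof of Lemma 10

Suppose, to the contrary, that every $v\in\mathcal K^\perp$ with $|v|\le2N$ has a test function with
$$|\mathcal D^2\mathcal R|<M^{-1.6}\quad\text{on the unit ball of }\mathcal K.\tag{25}$$

### 6.1. Class I

Here $G=\operatorname{diag}(\sec X_1,\dots,\sec X_{2N})$. By choosing a maximal minor, write $\mathcal K$ as a graph
$$y_j=\sum_{i\in\mathcal I}a_{ji}y_i\quad(j\notin\mathcal I),\qquad|a_{ji}|\le1.$$
Coordinate subspaces are split, so some entry $a=a_{ji}$ has $|a|\ge M^{-0.6}$. For any such entry, put
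$$u=e_i+\sum_{j'\notin\mathcal I}a_{j'i}e_{j'}\in\mathcal K,\qquad v=e_j-\sum_{i'\in\mathcal I}a_{ji'}e_{i'}\in\mathcal K^\perp.$$
The supports of $u$ and $v$ meet only in $\{i,j\}$. In (13), a secant appears only if the corresponding coordinate of $v$ is nonzero. So along the line $y=su$ only two secants vary, those of
$$\phi=X_i+s\qquad\text{and}\qquad\chi=X_j+as.$$
The others that appear are constants of modulus at most $M^\varepsilon$. Thus $\cos^2\phi\,\cos^2\chi\,\mathcal R(su)$ is an exponential polynomial in $s$.

Since $|\mathcal D(X)|\ge M^{-2\varepsilon}$, Lemma 3 gives an interval of length $c$ on which $|su|\le1$ and $|\mathcal D(X+su)|\ge cM^{-2\varepsilon}$. Use (25) on this interval and apply Lemma 3 again:
$$|\cos^2\phi\,\cos^2\chi\,\mathcal R(su)|\le M^{-1.5}\qquad(s\in\mathbb C,\ |s|\le20).\tag{26}$$
Let $s_l=s_0+l\pi$, $0\le l\le3$, be zeros of $\cos\phi$, with $s_0\in[0,\pi)$.

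**The poles must nearly coincide.** Suppose $|\cos\chi(s_l)|\ge M^{-0.05}$ for some $l$. Integrate over the circle $|s-s_l|=M^{-0.05}/10$. By (26), the residue of $\mathcal R(su)$ at $s_l$ is $O(M^{-1.35})$. By (13), this residue is $\pm a^2+O(|a|M^{-0.9})$, which has modulus at least $M^{-1.2}/2$. This is a contradiction.

So $|\cos\chi(s_l)|<M^{-0.05}$ for all four $l$. Hence $a$ is within $CM^{-0.05}$ of an integer. That integer is not zero, because $|\cos X_j|\ge M^{-\varepsilon}$. Therefore
$$a=\pm1+O(M^{-0.05}),\qquad X_j\equiv\pm X_i+O(M^{-0.05})\pmod\pi.$$
By the definition of $P$, two coordinates in the same half cannot satisfy the second relation. So $i$ and $j$ lie in different halves, and $B_{ij}=0$.

Also $|a_{j'i}|<M^{-0.6}$ for every $j'\ne j$. Otherwise the same argument would put $j'$ in the half containing $j$, with $X_{j'}\equiv\pm X_j+O(M^{-0.05})$ modulo $\pi$. Thus, for bounded $s$, all coordinates other than the $i$-th and $j$-th move by $O(M^{-0.6})$.

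**Nearly coinciding poles cannot cancel.** Let $s_l'=s_0'+l\pi/|a|$ be the zero of $\cos\chi$ near $s_l$. Since $W_0$ has degree at most one in each variable, each pure second derivative of $W_0$ changes sign when its variable moves by $\pi$. So, for some constants $b,b'$,
$$B_{ii}(s_l)=2+(-1)^lb+O(M^{-0.6}),\qquad B_{jj}(s_l')=2+(-1)^lb'+O(M^{-0.6}).\tag{27}$$

No term of (13) contains both varying secants. With signs independent of $l$, the double-pole coefficients at $s_l$ and $s_l'$ are
$$a^2\big(\pm(-1)^lq_i(s_lu)-B_{ii}(s_l)/K\big),\qquad a^{-2}\big(\pm(-1)^lq_j(s_l'u)-B_{jj}(s_l')/K\big).$$
The terms containing $\sec\chi$ have total residue $\pm(-1)^l/a+O(M^{-0.9})$ at $s_l'$.

Integrate $(s-s_l)\mathcal R(su)$ over $|s-s_l|=1$. By (26), the two double-pole coefficients, plus $s_l'-s_l$ times this residue, add up to $O(M^{-1.5})$. This first shows that $s_l'-s_l=O(M^{-0.9})$. Now use (27), and the fact that $s_l$ and $s_l'$ are affine in $l$. We obtain
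$$\frac{2(a^2+a^{-2})}{K}=(-1)^lQ_1(l)+O(M^{-1.5})\qquad(l=0,1,2,3),$$
where $Q_1$ is a polynomial of degree at most 2. Adding these equations with weights $1,3,3,1$ eliminates $Q_1$ and gives $1/K=O(M^{-1.5})$. This is impossible.

### 6.2. Class II

We first prove three exact statements, which do not involve $K$ or $\varepsilon$. By the *compression* of a symmetric matrix to a subspace we mean the restriction of its quadratic form.

**(A)** *Let $w$ be a real finite exponential sum on $\mathbb R^d$ whose frequencies span $\mathbb R^d$. Then $\det D^2w\not\equiv0$. Moreover, for generic real $\zeta$, $D^2w(-is\zeta)^{-1}\to0$ as $s\to+\infty$.*

Write $w=\sum c_ke^{ik\cdot y}$. The Cauchy–Binet formula gives
$$\det D^2w=(-1)^d\sum_T(\det T)^2\prod_{k\in T}c_ke^{ik\cdot y},$$
where $T$ ranges over bases made of frequencies. Give $k$ the weight $k\cdot\zeta$. For generic $\zeta$ the weights are distinct, so the greedy algorithm produces the unique basis of maximal total weight. Its term dominates as $s\to\infty$.

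The cofactors involve only independent sets of $d-1$ frequencies. Since the frequency set is symmetric, each such set extends to a basis by a frequency of positive weight. So the cofactors grow strictly more slowly. This proves (A).

For $w=W$, the argument also shows that the maximum of $k\cdot\zeta$ over the frequencies of $\det H$ equals the maximal weight of a basis. By continuity this holds for all $\zeta$.

**(B)** *Let $x\in\mathbb R^N$ satisfy $P(x)\ne0$, and let $\mathcal U$ be a nonzero proper subspace. Then the compression of $H^{-1}$ to $\mathcal U^\perp$ is not constant on $x+\mathcal U$.*

By Jacobi's identity, the determinant of this compression is $\det(H|_{\mathcal U})/\det H$. No sum of Fourier terms of $W$ vanishes at $x$. So the restrictions to $\mathcal U$ of all frequencies of $W$ occur in $W|_{x+\mathcal U}$. By (A), the numerator is not identically zero on $x+\mathcal U$.

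Take a generic $\zeta\in\mathcal U$ and follow $x-is\zeta$. The exponential growth rate of the numerator is at most the weight of some set $T$ of frequencies whose restrictions form a basis of $\mathcal U^*$. The growth rate of the denominator is the maximal weight of a basis of $\mathbb R^N$, because no sum of Fourier terms of $\det H$ vanishes at $x$.

The spaces $\operatorname{span}T$ and $\mathcal U^\perp$ are complementary. By the first condition of class II, some frequency lies in neither. Choose its sign so that its weight is positive, adjoin it to $T$, and complete to a basis using frequencies of nonnegative weight. This basis is heavier than $T$. So the quotient tends to zero. As it is not identically zero, it is not constant. This proves (B).

**(C)** *Suppose $P(X^\pm)\ne0$ and $N\le\dim\mathcal K<2N$. If the compression of $G(X+y)$ to $\mathcal K^\perp$ is a polynomial in $y\in\mathcal K$, then $\mathcal K$ is one of the two halves.*

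The product of this polynomial with $\mathcal D(X+y)$ is bounded. Along each line through $0$, the latter function is almost periodic and nonzero at $0$. So the polynomial is constant.

Let $\mathcal V^\pm$ be the projections of $\mathcal K^\perp$ to the two halves. Since $\mathcal K\supset(\mathcal V^+)^\perp\oplus0$, statement (B) forces $\mathcal V^+$ to be $0$ or $\mathbb R^N$. The same holds for $\mathcal V^-$. So if $\mathcal K$ is not a half, then $\mathcal K=\{(y,Ay)\}$ with $A$ invertible, and
$$AH(X^++y)^{-1}A^\top+H(X^-+Ay)^{-1}$$
is constant. By (A), the constant is zero. Inverting gives $H(X^++y)+A^\top H(X^-+Ay)A=0$. Thus $W(X^++y)+W(X^-+Ay)$ is affine and bounded, hence constant. This contradicts the second condition of class II, and proves (C).

**The space $\mathcal K$ is close to a half.** Let $\mathsf p$ be the orthogonal projection onto $\mathcal K$, let $\mathsf p^\perp=\mathrm{Id}-\mathsf p$, and put
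$$\Theta(X,\mathcal K)=\int_{y\in\mathbb R^{2N},\,|y|\le1}\Big|\mathcal D(X+\mathsf py)^{13}\,\nabla_y^{11}\big[\mathsf p^\perp G(X+\mathsf py)\mathsf p^\perp\big]\Big|^2dy.$$
This function is real analytic on the compact product of $\mathbb T^{2N}$ and a Grassmannian. Let $\rho(\mathcal K)$ be the distance from $\mathcal K$ to the nearer half. By (C), $\Theta$ vanishes only where $|P(X^+)P(X^-)|\rho(\mathcal K)$ does.

We use the Łojasiewicz inequality [BM, Theorem 6.4]: if $g_1,g_2$ are continuous subanalytic functions on a compact subanalytic set and $g_1^{-1}(0)\subset g_2^{-1}(0)$, then $|g_2|\le C|g_1|^\vartheta$ for some $\vartheta\in(0,1]$. Thus
$$|P(X^+)P(X^-)|\,\rho(\mathcal K)\le C\Theta^\vartheta,$$
where $\vartheta$ depends only on $W$. We require $\varepsilon\le\vartheta/10$.

By (13) and (25), $\mathcal D^2(v\cdot Gv-Q)=O(M^{-0.9})$ on the unit ball. Lemma 3 gives the same bound for its derivatives. Since $\nabla^{11}Q=0$, Leibniz's rule and polarization in $v$ give $\Theta\le CM^{-1.8}$. Hence $\rho(\mathcal K)\le M^{-\vartheta}$.

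**This too is impossible.** After exchanging the halves if necessary, we have $\mathcal K=\{(y,Ay)\}$, where $a=\|A\|$ satisfies $cM^{-0.55}\le a\le CM^{-\vartheta}$. Choose unit vectors $e,v'$ with $A^\top v'=ae$, and take $v=(-ae,v')\in\mathcal K^\perp$.

Apart from $Q$, formula (13) is a sum of contributions from the two halves. For complex $|y|\le M^{\vartheta/2}$ we have $|\det H(X^-+Ay)|\ge cM^{-\varepsilon}$. So the contribution of the second half is holomorphic there and bounded by $M$. On $|y|\le1$ it is therefore within $M^{-2}$ of a polynomial whose degree is bounded in terms of $\vartheta$.

Absorb this polynomial into $Q$. On $|y|\le1/2$, (25) then gives
$$a^2\det H(X^++y)^2\,\big(e\cdot H(X^++y)^{-1}e-Q_2(y)\big)=O(M^{-1.5}+aM^{-0.9})=o(a^2),$$
where $Q_2$ is a polynomial of bounded degree.

Suppose this occurs for arbitrarily large $K$. Pass to a subsequence along which $e$ and $X^+$ modulo $2\pi$ converge. Since $\det H\not\equiv0$, the polynomials $Q_2$ stay bounded, and we may assume that they converge. In the limit, $e\cdot H^{-1}e$ is a periodic polynomial, hence constant. For $N\ge2$ this contradicts (B) with $\mathcal U=e^\perp$. For $N=1$ it contradicts the fact that $W''$ is not constant. Lemma 10 is proved. ∎

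## 7. Proof of the theorems

### Entropy and mean exponents

The exponents of a symplectic cocycle come in opposite pairs, so the top $N$ are nonnegative. By the multiplicative ergodic theorem, Proposition 9 and (2),
$$\mathbb E\sum_{i=1}^N\lambda_i=\mathbb E\log\|{\wedge^N}T_{\{0\}}\|-(\log M)\lim_k\Delta_k=N\log K+\ell+O(K^{-c}).\tag{28}$$
Pesin's formula [P] says that the entropy of a $C^2$ volume-preserving diffeomorphism is the mean sum of its positive exponents. This proves Theorem 1(a), after decreasing $c$.

Since every $\lambda_i\le\log M$, (28) also gives $\mathbb E\lambda_i=\log K+O(1)$.

### Individual exponents in class I

For fixed $n$, the law of $(x_0,\dots,x_{n-1})$ tends to the uniform law as $K\to\infty$, uniformly in the noise. To see this, fix $x_{-1}$ and the noise, and regard $\Phi=\sum_{t\le j}k_t\cdot x_t$ as a function of $x_0$. Here $k_t\in\mathbb Z^N$, $k_j\ne0$, and we may assume $j\ge1$.

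Let $\chi=\prod_{t<j}g(x_t)$, where $0\le g\le1$ is a smooth cutoff supported in $\{\det H\ne0\}$. We have
$$\partial x_t/\partial x_0=K^t\big(H(x_{t-1})\cdots H(x_0)+O(1/K)\big).$$
So the vector field $\chi\nabla\Phi/|\nabla\Phi|^2$ is $K^{-j}$ times a uniformly $C^1$ function of $x_0,\dots,x_{j-1}$. Its divergence in $x_0$ is $O(1/K)$. Integration by parts gives $\int\chi e^{i\Phi}dx_0=O(1/K)$. The choice of $g$ makes $\mathbb E(1-\chi)$ arbitrarily small, and the convergence follows.

Next, $K^{-n}\|T_{[0,n)}\|=\max_i\prod_{t<n}|\cos x_{t,i}|+O_n(1/K)$. The logarithm is upper semicontinuous, and $\log|\cos|$ has mean $-\log2$ and finite variance. By subadditivity,
$$\limsup_{K\to\infty}(\mathbb E\lambda_1-\log K)\le-\log2+Cn^{-1/2}.$$
Let $n\to\infty$ and compare with (28). This gives $\mathbb E\lambda_i=\log(K/2)+o(1)$ for every $i\le N$.

### Absolutely continuous noise

The exponents are almost surely constant if every set that is invariant under almost every map $F+(\omega,0)$ is null or conull [Ki, Chapter I]. Such a set is invariant under almost every translation $(\omega-\omega',0)$. For an absolutely continuous law these translations generate $\mathbb T^N\times0$. So the indicator of the set is a function $g(y)$ of the second coordinate alone. Invariance then reads $g(x)=g(y)$, so $g$ is constant. This completes the proof of Theorem 2. ∎

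### The chaotic sea

Now take zero noise. We use two published results about a $C^2$ volume-preserving diffeomorphism of a closed manifold.

1. [HHTU, Theorem A]. Let $p$ be a hyperbolic fixed point. Let $\mathcal H^s$ be the set of Lyapunov-regular points whose Pesin stable manifold meets $W^u(p)$ transversally, and define $\mathcal H^u$ symmetrically. If both sets have positive volume, they agree almost everywhere. On their intersection the map is ergodic and has no zero exponent.
2. [P]. An ergodic component of positive volume with no zero exponent splits into finitely many cyclically permuted sets, on each of which the return map is Bernoulli.

On a fixed ball where $H$ is uniformly invertible, the equation $K\nabla W+\nabla W_0\in2\pi\mathbb Z^N$ has a solution $x_*$ for every large $K$. Then $p=(x_*,x_*)$ is a fixed point. All eigenvalues of the symmetric matrix $V(x_*)$ have modulus at least $cK$, so $p$ is hyperbolic. Put $\Sigma=\mathcal H^s\cap\mathcal H^u$.

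Let $\mathcal G_l$ be the set of points admitting two $N$-dimensional spaces of solutions with $|\xi(j)|\le L^{-|j|}|\xi(0)|$, one for $0\le j\le l$ and one for $-l\le j\le0$. These sets are closed and decreasing. Their intersection $\mathcal G$ contains $p$.

At a point of $\mathcal G$, let $l\to\infty$ in the disc construction (6). Montel's theorem gives a stable and an unstable disc whose orbits approach the given orbit exponentially, in forward and backward time respectively. At a Lyapunov-regular point these discs lie in the Pesin manifolds. They cross the discs of $p$ transversally. Hence $\mathcal G\subset\Sigma$ up to a null set.

By Kingman's theorem, $\lim_n\operatorname{def}[0,n)/n$ exists almost everywhere and is invariant. By Proposition 9, it is at most $\delta_1/2$ outside a set of volume $K^{-c}$. Let $\mathcal A$ be the invariant set of points outside $\Sigma$ where this limit is at most $\delta_1/2$.

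For $z\in\mathcal A$ and large $n$, at least half the times in $[0,n)$ are regular. By (4), the orbit visits $\mathcal G_l$ at least $n/2-2l$ times in this interval. Birkhoff's theorem gives $\mathrm{vol}(\mathcal A\cap\mathcal G_l)\ge\mathrm{vol}(\mathcal A)/2$ for every $l$. Letting $l\to\infty$ shows that $\mathrm{vol}(\mathcal A)=0$. Therefore
$$\mathrm{vol}(\Sigma)\ge1-K^{-c}.$$

Replacing $F$ by a positive power changes neither $p$ nor the stable and unstable manifolds. By the first cited result, every such power is ergodic on $\Sigma$. By the second, $F|_\Sigma$ is Bernoulli. This proves Theorem 1(b).

Finally, the exponents are constant on $\Sigma$, and $0\le\lambda_i\le\log M$ almost everywhere. So their values on $\Sigma$ differ from their means by $O(K^{-c}\log K)$. Theorem 1(c) follows from the estimates for the means, after decreasing $c$. ∎

## References

[BC] P. Berger, P. D. Carrasco, Non-uniformly hyperbolic diffeomorphisms derived from the standard map, *Comm. Math. Phys.* 329 (2014).

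[BM] E. Bierstone, P. Milman, Semianalytic and subanalytic sets, *Publ. Math. IHÉS* 67 (1988).

[BXY] A. Blumenthal, J. Xue, Y. Yang, Lyapunov exponents for random perturbations of coupled standard maps, arXiv:2004.10626.

[BXYo] A. Blumenthal, J. Xue, L.-S. Young, Lyapunov exponents for random perturbations of some area-preserving maps including the standard map, *Ann. of Math.* 185 (2017).

[Ca] P. D. Carrasco, Random products of standard maps, *Comm. Math. Phys.* 377 (2020).

[Ch] B. V. Chirikov, A universal instability of many-dimensional oscillator systems, *Phys. Rep.* 52 (1979).

[D] P. Duarte, Plenty of elliptic islands for the standard family of area preserving maps, *Ann. Inst. H. Poincaré Anal. Non Linéaire* 11 (1994).

[HHTU] F. Rodriguez Hertz, M. A. Rodriguez Hertz, A. Tahzibi, R. Ures, New criteria for ergodicity and nonuniform hyperbolicity, *Duke Math. J.* 160 (2011).

[Ki] Y. Kifer, *Ergodic Theory of Random Transformations*, Birkhäuser, 1986.

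[O] OpenAI, Positive metric entropy for the standard map at large parameters, preprint, September 2026, github.com/openai/math.

[P] Ya. B. Pesin, Characteristic Lyapunov exponents and smooth ergodic theory, *Russian Math. Surveys* 32 (1977).

[S] S. Slijepčević, Positivity of metric entropy of the standard map at large parameters, arXiv:2611.09361.
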